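\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\UH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ch}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\En}{\mathcal E}
\newcommand{\XX}{\mathsf X}
\newcommand{\MM}{\mathbf M}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\CUE}{\mathrm{CUE}}

\begin{document}
\title[The maximum for multi-cut ensembles]{The law of the maximum of the characteristic polynomial for multi-cut unitary ensembles}
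\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotic law of the maximum of the centered log-characteristic polynomial of a unitarily invariant Hermitian matrix, for a regular real-analytic potential with any number of cuts. After subtracting $\log N-\frac34\log\log N$, the maximum is asymptotically a Gumbel variable shifted by the logarithm of a critical Gaussian multiplicative chaos, whose mass on each cut is weighted by a discrete Gaussian vector. This law is quasi-periodic in $N$, and it converges if and only if there is a single cut. In the bulk, tightness and the Gumbel form hold for singular potentials as well. The proof compares the eigenvalues in total variation with a macroscopic tilt of the CUE, and then identifies the conditional law of the extremes given the limiting field.
\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be real analytic on $\R$, with $V(x)/\log(1+x^2)\to\infty$ as $|x|\to\infty$. Let $A_N$ be an $N\times N$ Hermitian matrix with density proportional to $e^{-N\Tr V(A)}$. The equilibrium measure $\rho(x)dx$ is supported on a union $J=J_0\cup\dots\cup J_r$ of disjoint compact intervals, the \emph{cuts}. The \emph{bulk} is the set $\{\rho>0\}$. The potential is \emph{regular} if $\rho$ is positive inside each cut, vanishes like a square root at the endpoints, and the Euler--Lagrange inequality is strict off $J$. We study
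\[
Q_N(z)=\log|\det(z-A_N)|-N\int\log|z-x|\,\rho(x)dx,\qquad M_N=\max_{z\in\C}Q_N(z).
\]
By the maximum principle, $M_N$ is attained on $J$.

Fyodorov and Simm \cite{FS16} predicted that for the GUE the maximum equals $\log N-\frac34\log\log N$ plus a variable that converges in law. Lambert and Paquette \cite{LP} proved the leading order for every regular potential, with any number of cuts. Bourgade, Lopatto and Zeitouni \cite{BLZ} obtained the leading order for Wigner matrices and one-cut $\beta$-ensembles. They posed convergence in law as a problem, and expected similar asymptotics in the bulk when there are several cuts. Augeri and Zeitouni \cite{AZ} reached the second order term for Jacobi matrices with independent entries, which include the Gaussian $\beta$-ensembles. For several cuts, we know of no result beyond the leading order.

More is known on the circle, where the conjecture is due to Fyodorov, Hiary and Keating \cite{FHK}. The first two orders for the CUE were found in \cite{ABB,PZ18}. For the circular $\beta$-ensembles, tightness was proved in \cite{CMN} and convergence in law by Paquette and Zeitouni \cite{PZ25}. The mass of the critical chaos of these ensembles is the subject of the recent preprint \cite{LNPZ}. We do not use that work, and we claim no novelty for what our argument says about the total mass on the circle.

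\subsection*{Our results}
A \emph{log-field} on a bounded open subset of $\R$ is a centered Gaussian distribution whose covariance is $-2\log|u-v|$ plus a function smooth up to the boundary. Fix a smooth, even, compactly supported probability density $\eta$, and put $\eta_\epsilon=\epsilon^{-1}\eta(\cdot/\epsilon)$. The \emph{critical chaos} of a distribution $y$ is
\begin{equation}\label{chaos}
\ch[y](du)=\lim_{\epsilon\to0}\sqrt{\log(1/\epsilon)}\;\epsilon\,e^{y*\eta_\epsilon(u)}du .
\end{equation}
For a log-field this limit exists in probability, has no atoms and charges every open set \cite{DRSVa,DRSVb,Pow,JSW}. For continuous $g$ we have $\ch[y+g]=e^g\ch[y]$.

Write $\En(\sigma,\sigma')=-\iint\log|x-y|\,\sigma(dx)\sigma'(dy)$. For $\nu\in\R^{r+1}$ with $\sum\nu_j=0$, let $\sigma_\nu$ minimize $\En(\sigma,\sigma)$ among signed measures on $J$ with $\sigma(J_j)=\nu_j$ for all $j$. Put $q(\nu,\nu')=\En(\sigma_\nu,\sigma_{\nu'})$ and $q(\nu)=q(\nu,\nu)$. Let $\omega^*$ be the probability measure of least energy on $J$, and set
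\[
\Omega=\big(\textstyle\int_{J_j}\rho\big)_{j=0}^r,\qquad \omega=(\omega^*(J_j))_{j=0}^r,\qquad d_j=\mathbf 1_j-\omega ,
\]
where $\mathbf 1_j$ is the $j$th coordinate vector. The limit law involves two independent objects.
\begin{itemize}
\item The log-field $G$ on $J$ with covariance
\begin{equation}\label{covG}
\E\, G(x)G(y)=-2\log\frac{|x-y|}{\operatorname{cap}J}-2q(d_i,d_j),\qquad x\in J_i,\ y\in J_j .
\end{equation}
We put $Z_j=\int_{J_j}\rho^2\,d\ch[G]$.
\item The discrete Gaussian vector $\nu^\alpha$, defined for $\alpha\in(\R/\Z)^{r+1}$ with $\sum\alpha_j=0$. It takes values in $\{\nu\in\Z^{r+1}-\alpha:\sum\nu_j=0\}$, with probabilities $e^{-q(\nu)}/\theta(\alpha)$. Here $\theta(\alpha)$ is the normalizing sum.
\end{itemize}

\begin{theorem}\label{thm:main}
There is a constant $c>0$, depending only on $\eta$, such that for every regular $V$ and all $y_0,\dots,y_r\in\R$,
\begin{multline*}
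\Pr\Big[\max_{J_j}Q_N\le\log N-\tfrac34\log\log N+y_j\ \text{ for all }j\Big]\\
=\E\exp\Big(-c\sum_{j=0}^re^{-2y_j}\,e^{-2q(\nu^{N\Omega},\,d_j)}Z_j\Big)+o(1).
\end{multline*}
In particular, $M_N-\log N+\frac34\log\log N$ is tight.
\end{theorem}

The dependence on $N\Omega$ never cancels.

\begin{theorem}\label{thm:dich}
Let $V$ be regular. Then $M_N-\log N+\frac34\log\log N$ converges in law if and only if $J$ is connected.
\end{theorem}

Thus the convergence predicted by Fyodorov and Simm holds for every one-cut regular potential and fails for every multi-cut one. In the bulk, regularity can be dropped.

\begin{theorem}\label{thm:bulk}
Let $V$ be any real-analytic potential as above, and let $U$ be a nondegenerate compact interval in the bulk. Then $\max_UQ_N-\log N+\frac34\log\log N$ is tight. Each of its limit points has distribution function $\E\exp(-e^{-2y}Z)$ for some random $Z\in(0,\infty)$.
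\end{theorem}

We center by the equilibrium measure, as in \cite{BLZ}, whereas \cite{FS16} centers by the mean. We do not compute $c$.

\subsection*{General theory}
The proofs rest on two results about determinantal processes. Let $\T=\R/\Z$ and $\phi_m(u)=e^{2\pi imu}$ for $m\in\Z+\frac{N-1}2$. The eigenangles of a Haar unitary matrix $\mathsf U$ of size $N$ form the determinantal process $\CUE_N$. Its kernel is the projection onto the modes $|m|<N/2$,
\[
\Pi_N(u,v)=\frac{\sin\pi N(u-v)}{\sin\pi(u-v)} .
\]
Put $\mathrm d(m)=\big||m|-N/2\big|$. Throughout, $W$ and $I$ denote finite unions of open intervals with disjoint closures contained in $(0,1)$.

\begin{definition}\label{def:sine}
Operators $T_N$ from $L^2(W)$ to a Hilbert space are \emph{smoothing} if $\|T_N(\chi\phi_m)\|\le C_{\chi,p}\,\mathrm d(m)^{-p}$ for all $\chi\in C_c^\infty(W)$ and $p\geq1$, uniformly in $N$ and $m$. Hermitian kernels $0\le K_N\le1$ on $W$, and their determinantal processes, are \emph{sine-like} if $K_N-\Pi_N$ is smoothing.
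\end{definition}

By integration by parts, a kernel $\sum_\pm t_\pm(u,v)e^{\pm i\pi Nv}$ is smoothing if every $v$-derivative of $t_\pm$ is bounded in $L^2(du)$, uniformly in $v$ and $N$.

\begin{theorem}\label{thm:TV}
Let $\xi_N$ be sine-like on $W$, and let $W'\Subset W$. For $L\ge1$ and $N\ge40L^2$ there is a probability density $\mathfrak q_{N,L}$ with respect to $\CUE_N$ with the following properties.
\begin{enumerate}
\item[(a)] The restrictions to $W'$ of $\xi_N$ and of $\mathfrak q_{N,L}\cdot\CUE_N$ are within $C_pL^{-p}$ in total variation, for every $p$.
\item[(b)] $\mathfrak q_{N,L}$ is a polynomial in $\det\mathsf U^{\pm1}$ and the traces $\Tr\mathsf U^{\pm k}$, $k\le20L^2$. Its degree and coefficients are bounded in terms of $L$, and $\E\,\mathfrak q_{N,L}^2\le e^{CL^4}$.
\end{enumerate}
The constants depend only on $W$, $W'$ and the constants in Definition \ref{def:sine}.
\end{theorem}

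Put $a_N=2\log N-\frac32\log\log N$ and $\xi_N^0=\xi_N-N\,du$. Given $I\Subset W$ and $\chi\in C_c^\infty(W)$ equal to $1$ near $\bar I$, define the \emph{local field}
\begin{equation}\label{local}
\XX_N(u)=2\int\log|u-v|\,\chi(v)\,\xi^0_N(dv).
\end{equation}
We give the upper semicontinuous functions with values in $[-\infty,\infty]$ the compact metrizable topology of hypo-convergence. In it, suprema over compact sets are upper semicontinuous and suprema over open sets are lower semicontinuous. For a diffuse measure $\lambda$, let $\Poi(\lambda)$ be the law of the function that equals $x$ at $u$ for each atom $(u,x)$ of a Poisson process of intensity $\lambda(du)e^{-x}dx$, and equals $-\infty$ elsewhere.

\begin{theorem}\label{thm:general}
Let $\xi_N$ be sine-like on $W$. Then $\xi_N^0$ is tight as a distribution on $W$. Suppose that $\xi_N^0\Rightarrow\zeta$ along a subsequence, and let $\XX$ be the corresponding limit of $\XX_N$. Then $(\XX_N-a_N)|_I$ converges jointly with $\xi_N^0$, and the conditional law of its limit given $\zeta$ is $\Poi(c\,\ch[\XX])$.
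\end{theorem}

\subsection*{Proof overview}
We do not use a second moment method. Take a subsequential joint limit of the CUE field and its extremes, and consider the conditional law of the extremes given the field. Moving the eigenvalues by $O(1/N)$ shows that this law is local and covariant under smooth shifts of the field. Theorem \ref{thm:TV} shows that all sine-like processes share it. Applied to independent copies of the CUE and to smaller CUEs, this gives spatial independence and a tail bound at every scale.

These properties force the extremes to be Poisson, with intensity a multiple of the critical chaos. The last step is the Liouville property of the three-dimensional Bessel process. The multiple could depend on the subsequence, and we use \cite{PZ25} only to exclude this. Characterizing a chaos by its covariance under shifts is an idea of Shamov \cite{Sha}, who treated the subcritical case.

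\subsection*{Organization}
Section \ref{sec:op} collects what we need about orthogonal polynomials. Section \ref{sec:tv} proves Theorem \ref{thm:TV}, and Section \ref{sec:ub} gives a tail bound for the CUE. Sections \ref{sec:cond} and \ref{sec:id} construct and identify the conditional law, which proves Theorem \ref{thm:general}. Theorems \ref{thm:main}--\ref{thm:bulk} are proved in Section \ref{sec:proofs}.

\subsection*{Notation}
We write $f\ll g$ for $f\le Cg$, and $f\asymp g$ for $f\ll g\ll f$. The trace and Hilbert--Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. We put $\Phi(x)=(1+x_+)e^{-x}$. Under $\CUE_N$ the traces converge to independent complex Gaussians \cite{DS}, and for real $f$ the Szeg\H o inequality \cite[Chapter 6]{Sim} gives
\begin{equation}\label{szego}
\E e^{\xi^0_N(f)}\le\exp\Big(\tfrac12\sum_k|k||\hat f_k|^2\Big).
\end{equation}

\section{Orthogonal polynomial background}\label{sec:op}

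In this section $\xi_N$ is the eigenvalue process of $A_N$, $\xi_N^0=\xi_N-N\rho\,dx$ and $X_N=2Q_N$. The map $F(x)=\int_{-\infty}^x\rho$ is a diffeomorphism of the bulk onto its image.

Let $\pi_k$ be the monic orthogonal polynomials for $e^{-NV}$, with norms $\gamma_k^{-1}$. Let $Y_N$ be the associated Riemann--Hilbert matrix, whose first column is $(\pi_N,-2\pi i\gamma_{N-1}^2\pi_{N-1})^t$. With $g(z)=\int\log(z-x)\rho(x)dx$ and $\ell$ the Euler--Lagrange constant, put
\begin{gather*}
\MM_N=e^{-N\ell\sigma_3/2}Y_Ne^{-N(g-\ell/2)\sigma_3},\\
\mathbf v_N=e^{-NV/2}e^{-N\ell\sigma_3/2}Y_N\binom10,\qquad
\mathbf e_N=\binom{e^{i\pi N(1-F)}}{e^{-i\pi N(1-F)}} .
\end{gather*}
The Christoffel--Darboux formula for the kernel of $\xi_N$ reads
\begin{equation}\label{CD}
K_N(x,y)=\frac{\det(\mathbf v_N(x),\mathbf v_N(y))}{-2\pi i(x-y)} .
\end{equation}
The steepest descent analysis of \cite{DKMVZ} gives the following, uniformly in $N$. Section 4 there treats regular potentials and Section 5 singular ones; see also the account in \cite[Section 2]{LP}.
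\begin{enumerate}
\item[(R1)] $\gamma_N^2e^{N\ell}\asymp\gamma_{N-1}^2e^{N\ell}\asymp1$, so $\mathbf v_N$ is bounded in $L^2(\R)$. For $\Im z\ge\epsilon$ we have $\|\MM_N(z)-\mathrm I\|\ll_\epsilon(1+|z|)^{-1}$. Also $\MM_N$ is bounded near each compact subset of the bulk.
\item[(R2)] In the bulk, $\mathbf v_N=S_N\mathbf e_N$ with $\det S_N=1$. The matrix $S_N$ extends analytically and boundedly to a complex neighborhood of each compact subset of the bulk.
\item[(R3)] Let $V$ be regular and let $b$ be an endpoint of a cut. Then $\|\MM_N(z)\|\ll|z-b|^{-1/4}$ near $b$. There is $\epsilon_0>0$ such that $\|S_N(w)^{-1}S_N(z)\|\ll1$ whenever $z$ and $w$ are within $4\epsilon_0\kappa$ of a point of $J$ at distance between $\kappa$ and $2\kappa$ from $b$. Here $\kappa$ is small and $\kappa\geq(\log N)^{-5}$.
\end{enumerate}
The last bound is read off from the parametrices. At such distances, $S_N$ is the outer parametrix multiplied by $\mathrm I+O(N^{-1/2})$. Near $b$ the outer parametrix is $E(z)(z-b)^{\sigma_3/4}$ times a constant matrix, with $E^{\pm1}$ analytic and bounded. Finally, $E(w)^{-1}E(z)=\mathrm I+O(\kappa)$.

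Since $\E|\det(z-A_N)|^2=\gamma_N^{-2}\sum_{k\le N}\gamma_k^2|\pi_k(z)|^2$, the Christoffel--Darboux formula and (R1) give, as in \cite[Section 2]{LP},
\begin{equation}\label{expmom}
\E e^{X_N(z)}\ll\|\MM_N(z)\|^2/|\Im z|\qquad\text{for bounded }z .
\end{equation}

We also use the multi-cut central limit theorem \cite{Shc,BG}. Let $\mathcal H_0$ be the Hilbert space, for $\En$, of distributions on $J$ with zero mass on each cut. Let $\zeta_0$ be the centered Gaussian element with $\Var\En(\zeta_0,\sigma)=\frac12\En(\sigma,\sigma)$ for $\sigma\in\mathcal H_0$.
\begin{enumerate}
\item[(R4)] If $V$ is regular and $N\Omega\to\alpha$ modulo $\Z^{r+1}$, then $X_N$ converges on the upper half-plane $\UH$, in finite-dimensional distributions, to the potential $2\int\log|z-x|\,(\zeta_0+\sigma_{\nu^\alpha})(dx)$. Here $\zeta_0$ and $\nu^\alpha$ are independent.
\end{enumerate}
Let $\mu$ be a smooth probability measure on $J_j$. This potential, averaged against $\mu$, equals $-2\En(\zeta_0+\sigma_{\nu^\alpha},\mu-\omega^*)$. The component of $\mu-\omega^*$ orthogonal to $\mathcal H_0$ is $\sigma_{d_j}$. Hence the boundary value of the limit is
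\begin{equation}\label{bv}
G(x)-2q(\nu^\alpha,d_j),\qquad x\in J_j,
\end{equation}
with $G$ as in \eqref{covG}.

Let $\mathcal R$ be the real span of the functions $x\mapsto\Re\frac{w}{z-x}$, with $w\in\C$ and $z\in\UH$. For $f\in\mathcal R$, let $\Pr^f$ be the law with density proportional to $e^{\xi_N^0(f)}$.

\begin{lemma}\label{lem:tilt}
Let $V$ be real analytic and let $f\in\mathcal R$.
\begin{enumerate}
\item[(a)] In the coordinate $u=F(x)$, the process $\xi_N$ under $\Pr^f$ is sine-like on every $W\Subset F(\text{bulk})$.
\item[(b)] $\E e^{\xi_N^0(f)}\asymp_f1$, and the harmonic functions $X_N|_\UH$ are tight.
\end{enumerate}
\end{lemma}

\begin{proof}
By (R2), $\det(\mathbf v_N(x),\mathbf v_N(y))=\det(S_N(y)^{-1}S_N(x)\mathbf e_N(x),\mathbf e_N(y))$. Moreover $S_N(y)^{-1}S_N(x)=\mathrm I+(x-y)T(x,y)$, where $T$ has bounded derivatives. So \eqref{CD} equals
\[
\frac{\sin\pi N(F(x)-F(y))}{\pi(x-y)}
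\]
plus a smoothing kernel. The function
\[
\frac1{\pi(x-y)\sqrt{\rho(x)\rho(y)}}-\frac1{\sin\pi(F(x)-F(y))}
\]
is smooth on the bulk. This proves (a) for $f=0$.

In general put $B=e^{f/2}$ and $K=K_N$. The kernel $K^f$ of $\Pr^f$ is the orthogonal projection onto $B\operatorname{ran}K$. Thus $(1-K^f)BK=0$ and $K^fB^{-1}(1-K)=0$, and so
\begin{equation}\label{Kf}
K^f-K=K^f(1-K)-(1-K^f)K=-K^fB^{-1}[B,K]-(1-K^f)B[B^{-1},K].
\end{equation}
By \eqref{CD}, (R1) and (R2), the commutators $[B^{\pm1},K]$ are smoothing on $W$. The factors to their left are bounded, which proves (a).

By \eqref{CD}, $\|[K,\psi]\|_2\ll\operatorname{Lip}(\psi)$. With \eqref{Kf}, this shows that the variance of $\xi_N(f)$ under $\Pr^{tf}$, which is $\frac12\|[K^{tf},f]\|_2^2$, is bounded for $0\le t\le1$. For the mean, differentiate the identity
\[
\E\,\frac{\det(z-A_N)}{\det(w-A_N)}=(Y_N(w)^{-1}Y_N(z))_{11}
\]
from \cite{FSt} at $w=z$. This gives $\E\,\xi_N^0\big(\frac1{z-\cdot}\big)=(\MM_N^{-1}\MM_N')_{11}(z)$, which is controlled by (R1). The first claim of (b) follows. The same estimates show that $\nabla X_N(z)$ is locally bounded in $L^2(\Pr)$, with norm $O((\Im z)^{-2})$ for $\Im z\geq1$. As $X_N$ is harmonic and vanishes at infinity, it is tight.
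\end{proof}

\section{Comparison with the circular ensemble}\label{sec:tv}

\begin{lemma}\label{lem:trace}
Determinantal processes with trace class kernels $0\le K,K'\le1$ are within $\|K-K'\|_1$ in total variation.
\end{lemma}

\begin{proof}
If $K\le K'$, the second process stochastically dominates the first \cite{Gol,Lyo}, and the distance is at most $\Tr(K'-K)$. So we may truncate the spectra and assume that both kernels have finite rank. Let $E$ project onto the sum of their ranges. Replacing each kernel $K$ by $(1-2\epsilon)K+\epsilon E$, we may also assume that both lie between $\epsilon E$ and $(1-\epsilon)E$.

Write $K'-K=D_+-D_-$, with $D_\pm$ the positive and negative parts. Move from $K$ to $K'$ in $n$ steps, each time adding $D_+/n$ and then subtracting $D_-/n$. For large $n$ all the intermediate kernels lie between $0$ and $1$. Summing the monotone bounds gives $\Tr D_++\Tr D_-$.
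\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:TV}]
We drop the index $N$. We may assume that $L$ is a large integer.

\emph{Step 1: extension to the circle.} Choose smooth real $\chi,\tilde\chi$ on $\T$ with $\chi^2+\tilde\chi^2=1$, where $\chi$ is supported in $W$ and equals $1$ on $W'$. The kernel $K'=\chi K\chi+\tilde\chi\Pi\tilde\chi$ satisfies $0\le K'\le1$ and agrees with $K$ on $W'$. We have
\[
K'-\Pi=\chi(K-\Pi)\chi+\chi[\Pi,\chi]+\tilde\chi[\Pi,\tilde\chi].
\]
The norm of $[\Pi,\chi]\phi_m$ involves only Fourier coefficients of $\chi$ of order at least $\mathrm d(m)$. Therefore $\|(K'-\Pi)\phi_m\|\ll_p\mathrm d(m)^{-p}$.

\emph{Step 2: truncation.} Let $E_L$ project onto the $4L$ modes with $\mathrm d(m)<L$, and put $K''=E_LK'E_L+(1-E_L)\Pi$. Then $0\le K''\le1$ and
\[
\|K'-K''\|_1\le2\|(K'-\Pi)(1-E_L)\|_1\ll_pL^{-p}.
\]
By \cite[Theorem 7]{HKPV}, the process of $K''$ is a mixture of the processes of projections $P$ that agree with $\Pi$ off the range of $E_L$. Each $P$ has rank $N+j$ with $|j|\le2L$.

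\emph{Step 3: correcting the rank.} Fix a smooth $w$ on $\T$ of unit norm that vanishes on $W$. Let $w_L$ be its normalized truncation to frequencies at most $L$. For $1\le s\le|j|$ put $\psi_s=w_L\phi_{m_s}$, where $m_s=\frac{N-1}2-4sL\operatorname{sgn}j$. These vectors are orthonormal. They lie in the range of $P$ if $j>0$, and in its kernel if $j<0$.

Hence $P'=P-\operatorname{sgn}j\sum_s\psi_s\psi_s^*$ is a projection of rank $N$. It agrees with $\Pi$ off the range of $E_{L'}$, where $L'=10L^2$. On $W'$ it differs from $P$ by at most $2L\|\one_{W'}w_L\|^2\ll_pL^{-p}$ in trace norm. Let $\mathfrak q$ be the density of the resulting mixture of the processes of the $P'$. Then (a) follows from Lemma \ref{lem:trace}.

\emph{Step 4: the density.} For a set $S$ of $N$ modes put $\Delta_S=\det(\phi_m(u_l))_{m\in S,\,l\le N}$, and let $S_0=\{|m|<N/2\}$. By the Cauchy--Binet formula, the process of $P'$ has density $|\sum_Sc_S\Delta_S/\Delta_{S_0}|^2$ with respect to the CUE. Here $\sum|c_S|^2=1$, and $S$ ranges over at most $2^{4L'}$ sets that differ from $S_0$ only in modes with $\mathrm d(m)<L'$. On the points $u_1,\dots,u_N$, expand $\phi_m=\sum_{i\in S_0}r_{m,i}\phi_i$. Then
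\[
\Delta_S/\Delta_{S_0}=\pm\det(r_{m,i})_{m\in S\setminus S_0,\ i\in S_0\setminus S}.
\]
For $m>0$, the $r_{m,i}$ are the coefficients of the remainder of $z^{N+a}$ modulo $\det(z-\mathsf U)$, for some $0\le a<L'$. The quotient is $\sum_{b\le a}h_bz^{a-b}$, where $h_k$ and $e_k$ denote the complete and elementary symmetric functions of the eigenvalues. We need only the top and bottom $L'$ coefficients of the remainder, and $e_{N-k}=\bar e_k\det\mathsf U$. So each $r_{m,i}$ that we need is a sum of at most $L'$ terms $\pm h_be_k$ or $\pm h_b\bar e_k\det\mathsf U$, with $b<L'$ and $k\le2L'$. For $m<0$ take complex conjugates. By Newton's identities, $\mathfrak q$ has the stated polynomial form.

Put $\varsigma=\sum_k2^{-k}|\Tr\mathsf U^k|/k$. Cauchy's estimate on $|z|=\frac12$ gives $|e_k|,|h_k|\le2^ke^\varsigma$. The minors have size at most $2L'$, so $\mathfrak q\le\exp(CL'^2+CL'\varsigma)$. By \eqref{szego}, $\varsigma$ is subgaussian uniformly in $N$. This completes (b).
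\end{proof}

\section{Upper bound for the circular ensemble}\label{sec:ub}

Until Section \ref{sec:proofs}, $X_N(u)=2\log|\det(1-e^{-2\pi iu}\mathsf U)|$ denotes the CUE field. We need a tail bound of the sharp order, uniform in $N$. The proof combines the Szeg\H o recursion, as in \cite{CMN}, with the usual first crossing argument for branching random walks.

\begin{proposition}\label{prop:tail}
For all $N\ge3$ and $x\in\R$, $\Pr[\max_\T X_N\geq a_N+x]\ll\Phi(x)$.
\end{proposition}

\begin{proof}
Let $\Psi_k$ be the reversed Szeg\H o polynomials for independent, rotation invariant Verblunsky coefficients $\alpha_k$ with $|\alpha_k|^2\sim\mathrm{Beta}(1,k+1)$. Put $\varphi_k(u)=\log|\Psi_k(e^{2\pi iu})|^2$. We may take $X_N\le\varphi_{N-1}+\log4$ \cite{KN,CMN}. Given the past, $\varphi_{k+1}(u)-\varphi_k(u)$ has the law of $\log|1-\alpha_k|^2$. In particular $\E e^{\varphi_k(u)}=(k+2)/2$. Put $S_k=\varphi_k-2\log(k+2)$ and $n=\log N$. It suffices to bound $\Pr[\max S_N>x-\frac32\log n]$ for $x\geq0$ and large $N$.

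The variables $\frac2{k+2}\int e^{\varphi_k}$ form a martingale of mean one, and $\max e^{\varphi_k}\le(k+1)\int e^{\varphi_k}$. By Doob's inequality, the event $\mathcal A=\{S_k(u)\le x\text{ for all }k,u\}$ fails with probability at most $e^{-x}$.

Let $k_s=\lceil e^{-s}N\rceil$ and $b_s=x-\frac32\log n+10\log(1+s)$. Suppose that $\mathcal A$ holds and that $\max S_N>b_0$. Let $s\le n/3$ be the largest integer with $\max S_{k_s}>b_s$. Then $s\le\sqrt n$, because $b_s>x$ for larger $s$. By Bernstein's inequality, there is an arc of length $\gg1/k_s$ on which
\begin{equation}\label{three}
\begin{gathered}
S_k\le x\quad(k\le N^{1/3}),\qquad S_{k_s}\ge b_s-1,\\
S_{k_j}-S_{k_s}\le1+10\log(1+j-s)\quad(s<j\le n/3).
\end{gathered}
\end{equation}
Let $\hat\Pr$ be the law tilted by $e^{\varphi_{k_s}(0)}$. By rotation invariance and Markov's inequality, the probability of a given value of $s$ is
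\begin{equation}\label{cross}
\ll e^{-b_s}\sum_{l\ge0}e^{-l}\,\hat\Pr\big[\eqref{three}\text{ holds at }u=0,\ S_{k_s}(0)-b_s+1\in[l,l+1)\big].
\end{equation}
Under $\hat\Pr$ the increments of $\varphi_k(0)$ are independent and at most $\log4$. They have mean $2/(k+3)$, variance $2/k+O(k^{-2})$ and third absolute moment $O(k^{-3/2})$. Thus $S_k(0)$ has bounded mean. We split the increments into three independent blocks.

First take $k\le k_*=\lfloor N^{1/3}\rfloor$. Let $R_k=x+C-(S_k-\hat\E S_k)$, with $C$ so large that $R$ is nonnegative up to and including the first time that $S$ exceeds $x$. Let $p$ be the probability that this time is greater than $k_*$. Optional stopping and Harris' inequality give $x+C\geq p\,\hat\E(R_{k_*})_+\gg p\sqrt n$. So $p\ll(1+x)/\sqrt n$.

Next take $k\geq k_{\lfloor n/3\rfloor}$. By the Berry--Esseen theorem, the walk $(S_{k_j}-S_{k_s})_j$ can be coupled within distance $1$ to a walk with $\mathcal N(0,2)$ steps, outside an event of probability $N^{-c'}$ for some $c'>0$. The Gaussian walk stays below a logarithmic barrier for $n/4$ steps with probability $O(n^{-1/2})$ \cite{PP}.

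Finally, given these two blocks, the sum of the middle block falls in a prescribed unit interval with probability $O(n^{-1/2})$, again by Berry--Esseen. Hence \eqref{cross} is
\[
\ll e^{-b_s}(1+x)n^{-3/2}=(1+x)e^{-x}(1+s)^{-10}.
\]
Summing over $s$ completes the proof.
\end{proof}

\section{The conditional law of the extremes}\label{sec:cond}

Fix a subsequence along which, for the CUE,
\begin{equation}\label{subseq}
(X_N-a_N,\ X_N,\ \det\mathsf U)\Rightarrow(\Xi,X,\Delta).
\end{equation}
The first coordinate is an upper semicontinuous function and the second is a distribution. The field $X$ is Gaussian with covariance $-2\log|2\sin\pi(u-v)|$. Until the end of Section \ref{sec:id}, $N$ runs along this subsequence.

Call a measurable set of distributions on $I$ \emph{invariant} if it is stable under adding restrictions of functions in $C^\infty(\T)$. Call it \emph{typical} if it is invariant and contains $X|_I$ almost surely. We take the limit \eqref{chaos} along a sequence so sparse that it converges almost surely for $X$. Then $\ch[y]$ is defined, diffuse and of full support for typical $y$. The next lemma is a simple case of a decomposition in \cite{JSW}.

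\begin{lemma}\label{lem:log}
If $y_1,y_2$ are log-fields on $I$, there are smooth Gaussian fields $g_i$, independent of $y_i$, such that $y_1+g_1$ and $y_2+g_2$ have the same law. So an invariant set that almost surely contains one log-field almost surely contains every log-field.
\end{lemma}

\begin{proof}
Extend the difference of the covariances to a smooth symmetric periodic kernel $k$, with Fourier matrix $(k_{ab})$. The diagonal matrix $k'$ with entries $\sum_b|k_{ab}|$ defines a smooth covariance. So does $k'+k$, by diagonal dominance.
\end{proof}

For a law $\PP$ on functions, write $\PP+g$ for its image under addition of $g$.

\begin{proposition}\label{prop:kernel}
For each $I$ there is a measurable family of laws $\PP_I(y)$, defined for typical $y$, such that
\begin{enumerate}
\item[(a)] the conditional law of $\Xi|_I$ given $(X,\Delta)$ is $\PP_I(X|_I)$;
\item[(b)] $\PP_I(y+g)=\PP_I(y)+g$ for every such $y$ and every smooth $g$.
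\end{enumerate}
On typical sets, these families are compatible with restriction and translation.
\end{proposition}

\begin{proof}
\emph{Shifts.} Let $g\in C^6(\T)$ have mean zero. Choose $h$, which is determined up to a constant, with
\[
g(u)=2\pi\int(h(u)-h(v))\cot\pi(u-v)\,dv .
\]
Then $|\hat g_k|=2\pi|\hat h_k|$ for $k\neq0$. Move every eigenangle by the map $T(u)=u+h(u)/N$, and put
\[
k_N(u,v)=\log\frac{\sin\pi(Tu-Tv)}{\sin\pi(u-v)} .
\]
The functions $Nk_N$ are bounded in $C^3$, and $2N\int k_N(\cdot,v)dv\to g$. The new field at $Tu$ is $X_N(u)+2\int k_N(u,v)\xi_N(dv)$. It equals $X_N(u)+g(u)+o(1)$ in probability, uniformly in $u$. The determinant is multiplied by $e^{2\pi i\int h}+o(1)$.

By a change of variables, the moved configuration is again a CUE under the weight $\exp\iint k_N\,d\xi_Nd\xi_N$. Insert $\xi_N=N\,du+\xi_N^0$ in the exponent. The part quadratic in $\xi_N^0$ tends to $0$ in probability. The linear part is $\xi_N^0(g)+o(1)$. The constant part is
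\[
-N^2\sum_{k\ge1}\frac1k\Big|\int e^{2\pi ikT(u)}du\Big|^2\longrightarrow-\frac12\sum_k|k||\hat g_k|^2 .
\]
So the weight converges to a function of $X$ with mean one, namely the Cameron--Martin density of the shift by $-g$. In particular the weights are uniformly integrable.

Under the limiting weight, $(\Xi+g,X+g,\Delta e^{2\pi i\int h})$ therefore has the law of $(\Xi,X,\Delta)$. Constant $h$ show that $\Delta$ is independent of $(\Xi,X)$. For general $h$, the conditional law $\PP(X)$ of $\Xi$ satisfies
\begin{equation}\label{cov}
\PP(X+g)=\PP(X)+g\qquad\text{almost surely, for each }g .
\end{equation}

\emph{Locality.} By \eqref{cov}, the restriction of $\PP(X)$ to $I$ is almost surely unchanged by each smooth mean-zero $g$ that vanishes on $I$. Such $g$ are dense in the subspace of the Cameron--Martin space of $X$ consisting of functions that vanish on $I$. The component of $X$ orthogonal to this subspace generates $\sigma(X|_I)$. By the zero-one law for Gaussian shifts, the restriction is a function $\PP_I(X|_I)$.

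\emph{A good version.} Let $\Gamma$ be an independent real Gaussian series on $\T$, with $k$th Fourier coefficient of standard deviation $|k|^{-10}$ for $k\ne0$. Consider the set of $y$ for which $\PP_I(y+\Gamma)-\Gamma$ is almost surely constant in $\Gamma$. Redefine $\PP_I(y)$ to be that constant. By \eqref{cov} and Fubini's theorem, this set contains $X|_I$ almost surely, and (a) is preserved. Any smooth $g$ agrees on $I$ with a smooth function of mean zero, and for the latter the laws of $\Gamma+g$ and $\Gamma$ are equivalent. So the set is invariant and (b) holds.

The compatibility relations hold almost surely for $X$, by rotation invariance. By (b), they define invariant sets.
\end{proof}

\begin{proposition}\label{prop:transfer}
Let $\xi_N$ be sine-like on $W$. Then $\xi_N^0$ is tight. Let $(\Xi',\zeta)$ be a limit point of $((\XX_N-a_N)|_I,\xi_N^0)$. Then $\XX|_I$ almost surely belongs to any given typical set, and the conditional law of $\Xi'$ given $\zeta$ is $\PP_I(\XX|_I)$.
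\end{proposition}

\begin{proof}
For the CUE, $X_N-\XX_N$ converges near $\bar I$ to a smooth function that is measurable with respect to $X$. By Proposition \ref{prop:kernel}, the conditional law of $\Xi'$ given $(X,\Delta)$ is $\PP_I(\XX|_I)$, and $\XX$ is a function of $\zeta|_W$.

For fixed $L$, the densities $\mathfrak q_{N,L}$ are bounded in $L^2$. Along a subsequence they converge to a polynomial in $\Delta^{\pm1}$ and the Fourier coefficients of $X$. A change of measure by such a density preserves the conditional law and the null sets. So the conclusion holds for $\mathfrak q_{N,L}\cdot\CUE_N$.

Take any $W'\Subset W$ containing the support of $\chi$. By Theorem \ref{thm:TV}, $\xi_N^0|_{W'}$ is tight. The law of $(\Xi',\zeta|_{W'})$ is within $O(1/L)$ in total variation of a law that satisfies the conclusion. Let $L\to\infty$, and then $W'\uparrow W$.
\end{proof}

\begin{corollary}\label{cor:two}
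\begin{enumerate}
\item[(a)] If $I_1,\dots,I_p$ have disjoint closures, then $\PP_{\bigcup I_i}(y)=\bigotimes_i\PP_{I_i}(y|_{I_i})$ for typical $y$.
\item[(b)] Let $Y$ be a stationary Gaussian field on $\R$ whose restrictions to bounded intervals are log-fields. Let $B\subset(\frac14,\frac12)$ be an open interval of length $e^{-t}/4$, with $t\ge0$. If $\Xi'$ is sampled from $\PP_B(Y(e^t\cdot))$, then
\[
\Pr[\sup_B\Xi'\ge x-2t]\ll\Phi(x),\qquad\text{uniformly in }t\text{ and }x .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Restrict $p$ independent copies of $\CUE_N$ to separated neighborhoods of the $I_i$. The union is sine-like, since the off-diagonal blocks of $\Pi_N$ are smoothing. On $I_i$, the local field of the union differs from the field $X^i$ of the $i$th copy by a smooth function of $(X^1,\dots,X^p)$. We compute the conditional law of the extremes given $\zeta$ in two ways. Proposition \ref{prop:transfer} gives the left side of (a) at $y=\XX$. Proposition \ref{prop:kernel}, applied to each copy, gives the right side. The identity defines an invariant set, so it holds for the log-field $(X^i|_{I_i})_i$. Now apply Lemma \ref{lem:log}.

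(b) Put $N'=\lfloor e^{-t}N\rfloor$, and place $\CUE_{N'}$ on a circle of length $N'/N$. On an interval of length $e^{-t}/2$ around $B$, this process is sine-like with parameter $N$. Its field converges to $X(e^t\cdot)$, and $a_{N'}-a_N\to-2t$.

Along a further subsequence, Proposition \ref{prop:kernel} gives it a family $\PP_B'$ of its own, for the extremes centered by $a_N$. By Proposition \ref{prop:transfer}, $\PP'_B$ and $\PP_B$ agree at its local field. By covariance they also agree at $X(e^t\cdot)$. Proposition \ref{prop:tail} now gives (b) with $X$ in place of $Y$.

By Lemma \ref{lem:log}, $Y+g_1$ and $X+g_2$ have the same law on an interval of length $\frac14$. Choose $C$ with $\Pr[\inf g_1>-C]\geq\frac12$. After rescaling, covariance bounds the probability in (b) by a constant times $\E\,\Phi(x-C-\sup g_2)\ll\Phi(x)$.
\end{proof}

\section{Identification with the critical chaos}\label{sec:id}

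\begin{proposition}\label{prop:id}
There is a constant $c>0$, independent of the subsequence \eqref{subseq}, such that $\PP_I(y)=\Poi(c\,\ch[y])$ for typical $y$.
\end{proposition}

Together with Proposition \ref{prop:transfer}, this proves Theorem \ref{thm:general}.

Lemma \ref{lem:log} lets us choose a convenient log-field. Let $k=\eta*\eta/\eta*\eta(0)$, and let $Y_t(u)$ be the centered Gaussian field with
\[
\E\,Y_s(u)Y_t(v)=2\int_0^{s\wedge t}k(e^l(u-v))\,dl .
\]
Let $(\FF_t)$ be its filtration, and put $Y=Y_\infty$. The field $Y^t=Y-Y_t$ is independent of $\FF_t$ and has the law of $Y(e^t\cdot)$. Work on $I=(\frac14,\frac12)$. For $a>0$ put
\begin{gather*}
R_t(u)=a+2t-Y_t(u),\qquad\mathcal B_{a,t}=\{u:R_s(u)\geq0\text{ for all }s\le t\},\\
D_t^a(du)=\one_{\mathcal B_{a,t}}R_te^{Y_t-t}du .
\end{gather*}
We use the following facts from \cite{DRSVa,DRSVb,Pow}. The events $\mathcal A_a=\{I\subset\mathcal B_{a,\infty}\}$ increase to an event of probability one. The martingale $D_t^a$ converges almost surely to a measure $D^a$. On $\mathcal A_a$, this limit equals the derivative martingale measure $D$, which is a constant multiple of $\ch[Y]$.

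\begin{proof}[Proof of Proposition \ref{prop:id}]
Given $\FF_\infty$, sample $\Xi'$ from $\PP_I(Y)$. By covariance, $\Xi^t=\Xi'-Y_t$ has conditional law $\PP_I(Y^t)$. So $(\Xi^t,(Y_s-Y_t)_{s\ge t})$ is independent of $\FF_t$, and it is stationary within $I$. Let
\[
\mathcal Z=\{u:\Xi'(u)\ge0\},\qquad\mu(\cdot)=\E[\#(\mathcal Z\cap\cdot)\mid\FF_\infty].
\]
Below, $H\Subset I$ is an interval.

\emph{Step 1: $\mu\le CD$.} Split $H$ into intervals $B$ of length between $e^{-t}/16$ and $e^{-t}/8$. By Corollary \ref{cor:two}(b) and the bound $|\Phi'|\le\Phi$,
\[
\Pr[\mathcal Z\cap B\ne\emptyset\mid\FF_t]\ll\sup_B\Phi(2t-Y_t)\ll\int_B\Phi(2t-Y_t)\,(e^t+|Y_t'|)\,du .
\]
On $\mathcal B_{a,t}$ we have $e^t\Phi(2t-Y_t)\le(R_t+1)e^{Y_t-t}$. Fix $l<t$. Since $k'(0)=0$, the variable $(Y_t-Y_l)'(u)$ is independent of $\FF_l$ and the path $(Y_s(u))_s$. Its absolute mean is $O(e^t)$. The martingale property of $D^{a+1}_t$ now gives
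\[
\E\Big[\one_{\mathcal A_a}\sum_B\one\{\mathcal Z\cap B\ne\emptyset\}\,\Big|\,\FF_l\Big]\ll\big(1+e^{-t}\sup_I|Y_l'|\big)\,D_l^{a+1}(H).
\]
Let $t\to\infty$. By Fatou's lemma, $\E[\one_{\mathcal A_a}\mu(H)\mid\FF_l]\ll D_l^{a+1}(H)$. Letting $l\to\infty$ gives $\mu(H)\le CD(H)$ on $\mathcal A_a$, with $C$ independent of $a$.

\emph{Step 2: the truncated intensity.} Let $\mu^a$ be the restriction of $\mu$ to $\mathcal B_{a,\infty}$. For $a'>a$ and $s>t$, Step 1 and Fatou's lemma give
\begin{align*}
\E[\one_{\mathcal A_{a'}}\mu^a(H)\mid\FF_t]&\le C\,\E[D_s^{a'}(H\cap\mathcal B_{a,s})\mid\FF_t]\\
&=CD_t^a(H)+C(a'-a)\,\E\Big[\int_H\one_{\mathcal B_{a,s}}e^{Y_s-s}du\,\Big|\,\FF_t\Big].
\end{align*}
The last term tends to $0$ as $s\to\infty$. Indeed, after tilting by $e^{Y_s-s}$, it involves the probability that a Brownian motion stays positive up to time $s$. Letting $a'\to\infty$, we obtain
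\begin{equation}\label{dom}
\E[\mu^a\mid\FF_t]\le CD_t^a .
\end{equation}

For $y\in\R$ and $b>0$, consider the random set
\[
\{u:\ \Xi^t(u)+y\ge0,\quad Y_s(u)-Y_t(u)\le b+2(s-t)\text{ for all }s\ge t\}.
\]
By stationarity its intensity is $\Lambda_t(y,b)\,du$, for some $\Lambda_t\in[0,\infty]$ that increases in both variables. The set $\mathcal Z\cap\mathcal B_{a,\infty}$ is the part of $\mathcal B_{a,t}$ described by the same conditions with $(y,b)=(Y_t(u),R_t(u))$.

Cut $H$ into intervals on which $Y_t$ varies by less than $\epsilon$. Monotonicity then squeezes $\E[\mu^a\mid\FF_t]$ between the two measures $\one_{\mathcal B_{a,t}}\Lambda_t(Y_t\pm\epsilon,R_t\pm\epsilon)du$. The lower bound and \eqref{dom} show that $\Lambda_t$ is finite.

On each line of direction $(1,1)$, $\Lambda_t$ has only countably many jumps. So the two bounds have the same limit as $\epsilon\to0$ for almost every $(y,b)$. Since $Y_t(u)$ has a density, it follows that for almost every $a$ and all integers $t\geq1$,
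\begin{equation}\label{Gt}
\E[\mu^a\mid\FF_t](du)=G_t(R_t(u))\,D_t^a(du)
\end{equation}
for deterministic functions $G_t$. By \eqref{dom}, we may take $0\le G_t\le C$.

\emph{Step 3: the Liouville property.} The left side of \eqref{Gt} is a martingale. By stationarity, so is $G_t(R_t)\one_{\mathcal B_{a,t}}R_te^{Y_t-t}$ at a fixed point $u$. Under the weight $a^{-1}\one_{\mathcal B_{a,t}}R_te^{Y_t-t}$, the process $R_t(u)$ is a three-dimensional Bessel process run at speed $2$. Thus $G_t(R_t)$ is a bounded martingale for this process.

Its limit is measurable with respect to the tail $\sigma$-field, which is trivial. So $G_t(R_t)$ equals a constant $c_a$. Letting $t\to\infty$ in \eqref{Gt} gives $\mu^a=c_aD^a$. On $\mathcal A_a$ this says that $\mu=c_aD$. Hence $\mu=c\,\ch[Y]$ for some $c\in[0,\infty)$.

\emph{Step 4: the Poisson property.} The spectral density of $Y$ is comparable to $(1+|\xi|)^{-1}$. So for each $x\in\R$, the fields $Y-x$ and $Y$ have equivalent laws on $I$. By covariance, the set $\{\Xi'\geq x\}$ therefore has conditional intensity $ce^{-x}\ch[Y]$.

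Consequently, under $\PP_I(y)$ the points $(u,\Xi'(u))$ with $\Xi'(u)>-\infty$ have intensity $c\,\ch[y](du)e^{-x}dx$, for $y=Y$. This property is invariant, so it holds for typical $y$. By translation and restriction, it holds on every $I$. The intensity is diffuse in $u$, and by Corollary \ref{cor:two}(a) the points over disjoint intervals are independent. A marked point process with these properties is Poisson \cite[Theorem 12.10]{Kal}.

\emph{Step 5: the constant.} By rotation invariance, the conclusion extends to the whole circle. Along the subsequence we therefore have
\[
\Pr[\max_\T X_N\le a_N]\to\E\exp(-c\,\ch[X](\T)).
\]
By \cite[Theorem 1.1]{PZ25}, $\max_\T X_N-a_N$ converges in law along the full sequence, to a randomly shifted Gumbel variable with a finite shift. The right side is strictly decreasing in $c$. So $c$ is positive and does not depend on the subsequence.
\end{proof}

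\section{Proofs of the main theorems}\label{sec:proofs}

We return to the notation of Section \ref{sec:op}, so that $X_N=2Q_N$.

\subsection{The bulk}
The following proposition and Lemma \ref{lem:tilt}(b) imply Theorem \ref{thm:bulk}.

\begin{proposition}\label{prop:bulk}
Let $V$ be real analytic, and suppose that $X_N|_\UH\Rightarrow X$ along a subsequence. Then $X$ has distributional boundary values on the bulk. For disjoint nondegenerate compact intervals $U_i$ in the bulk, the masses $Z^{(i)}=\ch[X\circ F^{-1}](F(U_i))$ lie in $(0,\infty)$, and
\[
\Pr\big[\max_{U_i}X_N\le a_N+x_i\text{ for all }i\big]\to\E\exp\Big(-c\sum_ie^{-x_i}Z^{(i)}\Big).
\]
\end{proposition}

\begin{proof}
Choose $I\Subset W\Subset F(\text{bulk})$ with $\bigcup F(U_i)\subset I$, and take $\chi$ as in \eqref{local}. Split $X_N=X_N^\chi+h_N$, where
\[
X_N^\chi(z)=2\int\log|z-x|\,\chi(F(x))\,\xi_N^0(dx).
\]
The function $h_N$ is symmetric under conjugation, and harmonic in a disc $\mathsf D$ around each point of $F^{-1}(\bar I)$. We claim that it is tight there.

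By \eqref{expmom}, $\int_{\partial\mathsf D}(X_N)_+$ is tight. Under the CUE, the statistic corresponding to $X_N^\chi(z)$ has mean zero and variance $O(\log(2/|\Im z|))$. By Theorem \ref{thm:TV}, $\int_{\partial\mathsf D}|X_N^\chi|$ is therefore tight too. So $h_N$ is bounded above in probability on smaller discs. It is also tight at each point of $\UH$, and Harnack's inequality proves the claim.

The difference $X_N^\chi\circ F^{-1}-\XX_N$ is a linear statistic with a smooth kernel. Hence $X_N\circ F^{-1}-\XX_N$ is tight in $C^\infty(\bar I)$. Pass to a subsequence along which all these objects converge jointly. Let $\Xi'$ be the limit of $(\XX_N-a_N)|_I$.

The decomposition shows that $X$ has boundary values, and that $X\circ F^{-1}-\XX$ is smooth near $\bar I$. It also shows that the normal derivative of $X$ is $2\pi$ times the limit of $\xi_N^0$ wherever $\chi\circ F=1$. Using a larger cutoff, we see that $\XX$ is measurable with respect to $X$.

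It remains to condition on all of $X$. For $f\in\mathcal R$, the statistic $\xi_N^0(f)$ converges to a linear functional $X[f]$, and these functionals generate $\sigma(X)$. By Lemma \ref{lem:tilt}(b), the limit under $\Pr^f$ is the original limit tilted by $e^{X[f]}$. By Lemma \ref{lem:tilt}(a), Theorem \ref{thm:general} applies under $\Pr^f$. So for bounded measurable $\Theta$,
\[
\E\Big[e^{X[f]}\Big(\Theta(\Xi')-\int\Theta\,d\Poi(c\,\ch[\XX])\Big)\Big]=0\qquad\text{for all }f\in\mathcal R .
\]
By uniqueness of Laplace transforms, the conditional law of $\Xi'$ given $X$ is $\Poi(c\,\ch[\XX])$. Adding the smooth function $X\circ F^{-1}-\XX$ turns this law into $\Poi(c\,\ch[X\circ F^{-1}])$. The limit has no points over the endpoints of the intervals, so the maxima converge. The masses lie in $(0,\infty)$ by the first conclusion of Proposition \ref{prop:transfer}.
\end{proof}

\subsection{The edges}

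\begin{proposition}\label{prop:edge}
Let $V$ be regular, and let $b$ be an endpoint of a cut. For every $y\in\R$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\Pr\Big[\max_{x\in J,\ |x-b|\le\delta}X_N(x)>a_N-y\Big]=0 .
\]
\end{proposition}

\begin{proof}
First consider $|x-b|\le\kappa_*=(\log N)^{-4}$. Since $\rho$ is bounded, $X_N(x)\le X_N(x+i/N)+C$, as in \cite[Section 5]{LP}. By subharmonicity, $e^{X_N(x+i/N)}$ is at most its average over the disc of radius $1/(2N)$ around that point. So \eqref{expmom} and (R3) give
\[
\E\max_{|x-b|\le\kappa_*}e^{X_N(x)}\ll N^2\int_{|x-b|\le2\kappa_*}|x-b|^{-1/2}dx\ll N^2(\log N)^{-2}=o(e^{a_N}).
\]

Next let $\kappa=2^{-k}\ge\kappa_*/2$. Cover the points of $J$ at distance between $\kappa$ and $2\kappa$ from $b$ by a bounded number of intervals $B=[x_0-\epsilon_0\kappa,x_0+\epsilon_0\kappa]$. It suffices to prove that
\begin{equation}\label{whitney}
\Pr[\max_BX_N>a_N-y]\ll_yk^{-2}.
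\end{equation}
Let $\mathsf D$ be the disc of radius $2\epsilon_0\kappa$ around $x_0$, and let $g_{\mathsf D}$ be its Green function. The Poisson--Jensen formula gives
\[
X_N=\mathsf H+\mathsf G,\qquad\mathsf G(x)=-2\int_{\mathsf D}g_{\mathsf D}(x,x')\,\xi_N^0(dx'),
\]
where $\mathsf H$ is the harmonic extension of $X_N|_{\partial\mathsf D}$.

By Jensen's inequality, $\max_Be^{\mathsf H/2}$ is at most a constant times the average of $e^{X_N/2}$ on $\partial\mathsf D$. By \eqref{expmom} and (R3), this average has mean $O(\kappa^{-3/4})$. Therefore
\[
\Pr[\max_B\mathsf H>2\log(1/\kappa)]\ll\kappa^{1/4}.
\]

Put $n=\lceil N\kappa^{3/2}\rceil$, and use the coordinate $u=\frac12+\frac Nn(F(x)-F(x_0))$ for $|x-x_0|<3\epsilon_0\kappa$. For small $\epsilon_0$ it takes values in $(\frac14,\frac34)$. As a function of $(x-x_0)/\kappa$, it is a diffeomorphism with uniformly bounded derivatives and inverse derivatives. By (R3) and the first paragraph of the proof of Lemma \ref{lem:tilt}, the process is sine-like with parameter $n$, uniformly in $k$ and $N$.

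We have $a_N-a_n\geq3\log(1/\kappa)-C$. So it remains to bound the probability of the event
\[
\mathcal G=\{\max_B\mathsf G>a_n+\log(1/\kappa)-y-C\},
\]
which depends only on the points in $\mathsf D$.

Under $\CUE_n$, the function $\mathsf G$ is the CUE field plus $\int\mathsf k(u,v)\,\xi_n^0(dv)$. Here $\mathsf k(u,\cdot)$ and $\partial_u\mathsf k(u,\cdot)$ are uniformly Lipschitz on $\T$ for $u$ in the image of $B$. By \eqref{szego} and the fundamental theorem of calculus, the supremum of this correction is subgaussian. With Proposition \ref{prop:tail}, this shows that $\mathcal G$ has $\CUE_n$-probability $O_y(\kappa^{1/3})$. Theorem \ref{thm:TV} and the Cauchy--Schwarz inequality give
\[
\Pr[\mathcal G]\ll_yL^{-10}+e^{CL^4}2^{-k/6}.
\]
The choice $L=\lceil k^{1/5}\rceil$ proves \eqref{whitney}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The law of $\nu^\alpha$ is continuous in $\alpha$. By compactness, we may assume that $N\Omega\to\alpha$. By (R4), Proposition \ref{prop:bulk} applies, with the boundary values \eqref{bv}.

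It remains to change coordinates. Mollifying $G\circ F^{-1}$ at scale $\epsilon$ gives an approximation of $G$ whose variance at $x$ is $\Var G*\eta_\epsilon(x)+2\log\rho(x)+o(1)$. On compact subsets of the bulk, the covariances of these two approximations differ by a bounded amount, and by $o(1)$ away from the diagonal. By \cite[Theorem 1.1]{JS}, their normalized exponentials have the same limit law. The variance contributes one factor $\rho$, and $du=\rho\,dx$ contributes another. So the pull-back of $\ch[G\circ F^{-1}]$ has the law of $\rho^2\ch[G]$.

This proves the formula with each $J_j$ replaced by a compact interval in its interior. Let these intervals increase to the interiors, and apply Proposition \ref{prop:edge}.
\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Theorem \ref{thm:dich}]
If $r=0$, then $\nu^\alpha=0$, and Theorem \ref{thm:main} gives convergence.

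Let $r\ge1$, and suppose that the maximum converges in law. Each of $\alpha=0,\pm\Omega$ is a limit point of $N\Omega$ modulo $\Z^{r+1}$. By Theorem \ref{thm:main} and uniqueness of Laplace transforms, the variables
\[
Z^\alpha=\sum_je^{-2q(\nu^\alpha,d_j)}Z_j
\]
have the same law for these three values of $\alpha$.

For $0<s<1$ we have $\E Z_j^s<\infty$. This follows from the corresponding bound for $D$ \cite{DRSVb} and from Lemma \ref{lem:log}, whose proof applies on any bounded interval. By concavity,
\[
(r+1)^{s-1}\le\frac{\E(Z^\alpha)^s}{\sum_j\E e^{-2sq(\nu^\alpha,d_j)}\,\E Z_j^s}\le1 .
\]
Completing the square, and using $d_j\equiv-\omega$ modulo $\Z^{r+1}$, we find
\[
\E e^{-2q(\nu^\alpha,d_j)}=e^{q(d_j)}\,\frac{\theta(\alpha+\omega)}{\theta(\alpha)} .
\]
The ratio of theta functions does not depend on $j$. Letting $s\uparrow1$, we conclude that it takes the same value at $\alpha=0,\pm\Omega$. As $\theta$ is even, this implies
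\begin{equation}\label{equal}
\theta(\omega+\Omega)\,\theta(\omega-\Omega)\,\theta(0)^2=\theta(\omega)^2\,\theta(\Omega)^2 .
\end{equation}
This is the equality case of an inequality of Regev and Stephens-Davidowitz \cite{RS}. We show that it cannot occur here.

Use the coordinates $\nu_1,\dots,\nu_r$, and write $q(\nu)=\pi\,\nu\cdot T\nu$. The Stieltjes transforms of the $\sigma_\nu$ are the holomorphic differentials on the hyperelliptic curve branched at $\partial J$, and $iT$ is a period matrix of this curve. By Poisson summation, $\theta$ is a constant multiple of the Riemann theta function $\vartheta(\cdot\,|\tau)$ with $\tau=iT^{-1}$. This is the period matrix with the two families of cycles exchanged.

Let $\vec\Theta(z)$ be the vector of second order theta functions, which is real for real $z$. Riemann's addition formula says that $\vartheta(z+w)\vartheta(z-w)=\vec\Theta(z)\cdot\vec\Theta(w)$. With $z=(\omega+\Omega)/2$ and $w=(\omega-\Omega)/2$, equation \eqref{equal} becomes
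\[
|\vec\Theta(z)|^2\,|\vec\Theta(w)|^2=\big(\vec\Theta(z)\cdot\vec\Theta(w)\big)^2 .
\]
So the two vectors are proportional. A Jacobian is an irreducible principally polarized abelian variety, and for such a variety the Kummer map $z\mapsto[\vec\Theta(z)]$ identifies only $z$ and $-z$ \cite[Theorem 4.8.1]{BL}. Hence $z\equiv\pm w$ modulo the period lattice, so one of the real vectors $\Omega$ and $\omega$ is integral. This is impossible, because all their coordinates lie in $(0,1)$.
\end{proof}

\end{document}
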